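\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}
\newcommand{\Span}{\operatorname{span}}\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Gtwo}{\mathrm G_2}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Dupin hypersurfaces with $(g,m)=(6,2)$]{The classification of compact Dupin hypersurfaces with $(g,m)=(6,2)$}
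\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to Lie sphere transformations, the compact hypersurfaces of $\Sph^{13}$ that have six principal curvatures of multiplicity two at every point. The principal curvatures are not assumed to be constant. The equivalence classes form a half-open interval, whose endpoint is the isoparametric family of adjoint orbits of $\Gtwo$. The proof rests on an analogue of the Cartan--M\"unzner polynomial for compact proper Dupin hypersurfaces.
\end{abstract}
\maketitle

\section*{Introduction}
A hypersurface of a round sphere is isoparametric if its principal curvatures are constant. M\"unzner \cite{Mu} showed that their number $g$ is $1,2,3,4$ or $6$. For $g=6$ they have a common multiplicity $m\in\{1,2\}$ \cite{Ab}, and Dorfmeister and Neher \cite{DN} proved homogeneity for $m=1$. Miyaoka's proof for $m=2$ \cite{Mi2} was questioned by Siffert \cite{Si}, who proposed to work with the associated Lagrangian submanifold of the complex quadric. Recently Qian and Tang \cite{QT} gave a short proof of homogeneity for $m=2$.

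\smallskip
These results belong to a wider classification problem. A hypersurface is \emph{proper Dupin} if its principal curvatures have constant multiplicities and each is constant along its own curvature distribution. The second condition is automatic for multiplicities at least two. Compact embedded proper Dupin hypersurfaces obey the same restrictions on $g$ and on the multiplicities as isoparametric ones \cite{Th,GH,St}. For $g\le3$ they are Lie equivalent to isoparametric hypersurfaces \cite{CR,Mi1}. This fails for $g=4$ and for $(g,m)=(6,1)$, by examples of Pinkall--Thorbergsson \cite{PT} and Miyaoka--Ozawa \cite{MO}. The published classification results for $g=4,6$ impose further conditions on the principal curvatures, such as constant cross-ratios; see \cite{Ce}.

\smallskip
In this paper we solve the problem for $(g,m)=(6,2)$, with no further condition. Write $\R^7=\R v\oplus\C^3$, let $\Omega$ and $\Upsilon$ be the K\"ahler form and the complex volume form of $\C^3$, and put
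\[
\psi_s=-\tfrac12(1-2s^2)\,\Omega\wedge\Omega+s\,v\wedge\Re\Upsilon,\qquad 0<s\le\tfrac12 .
\]
The quadratic form $|\omega|^2+\la\psi_s,\omega\wedge\omega\ra$ on $\Lambda^2\R^7$ has signature $(14,1)$ for $s<\frac12$ and $(14,0)$ for $s=\frac12$. It is therefore induced by a linear map $T_s:\Lambda^2\R^7\to\R^{14,1}$ with nondegenerate image. This map sends the Grassmannian $\Gr$ of oriented $2$-planes in $\R^7$ to unit vectors, that is, to oriented hyperspheres of $\Sph^{13}$. Let $M_s$ be the envelope of these spheres, regarded as a Legendre submanifold.

\begin{thA}
Let $M\subset\Sph^{13}$ be a compact connected embedded hypersurface with six distinct principal curvatures of multiplicity two at every point. Then $M$ is Lie equivalent to $M_s$ for exactly one $s\in(0,\frac12]$. Every such $s$ occurs, and $M$ is Lie equivalent to an isoparametric hypersurface if and only if $s=\frac12$.
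\end{thA}

The homogeneity theorem for $m=2$ is not used, and it follows as a special case. The first step of the proof works for all $g$ and all multiplicities.

\begin{thB}
Let $M\subset\Sph^{n+1}$ be a compact connected embedded proper Dupin hypersurface with $g\ge2$. There is a real homogeneous polynomial $P$ of degree $g$ on $\R^{n+2}\oplus\R^2$ such that the sphere with centre $p$ and signed radius $t$ is in oriented contact with $M$ if and only if $P(p,\cos t,\sin t)=0$. Moreover, $P(X,y)\neq0$ for all complex $(X,y)$ with $X\cdot X=y\cdot y$ and $|X|<|y|$.
\end{thB}

Like Siffert, we replace the hypersurface by a lift, but we use the Legendre lift and complexify it. Morse theory on the complexification gives Theorem~B. For $(g,m)=(6,2)$ it also shows that the curvature spheres have no monodromy. An Euler number then forces $M$ to be a complex manifold, and one focal manifold to be the quadric $Q^5\cong\Gr$.

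Several ingredients have predecessors. The Euler number $3$ goes back to Abresch and is the key to \cite{QT}, where the constancy of the principal curvatures makes it extremal. The action of reflections on cohomology is as in \cite{HPT}. Recognising a flag manifold from its $\PP^1$-fibrations is in the spirit of \cite{OSWW}. Varying the quadric that contains a focal manifold is the mechanism behind \cite{PT}. We do not classify the case $(g,m)=(6,1)$.

\smallskip
Section~\ref{s1} collects known results, and Section~\ref{s2} proves Theorem~B. Section~\ref{s3} treats the monodromy. In Section~\ref{s4} we identify the focal manifold, and in Section~\ref{s5} we complete the classification.

\section{Preliminaries}\label{s1}
Throughout, $M\subset\Sph^{n+1}$ is a compact connected embedded proper Dupin hypersurface with unit normal $\nu$ and $g\ge2$. Homology and cohomology have rational coefficients unless stated otherwise. Our reference for the first two subsections is \cite{CR}.

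\subsection*{Lie sphere geometry}
Equip $V=\R^{n+2}\oplus\R^2$ with the form $\la(X,y),(X',y')\ra=X\cdot X'-y\cdot y'$. The null line $[p:\cos t:\sin t]$ represents the oriented sphere with centre $p$ and radius $t$, and orthogonality means oriented contact. The \emph{Legendre lift} of $M$ is
\[
x\mapsto\lambda_x=\Span\{(x,1,0),(\nu,0,1)\}.
\]
Two hypersurfaces are \emph{Lie equivalent} if their lifts differ by an element of $\mathrm O(V)$.

Write the principal curvatures as $\cot\theta_j$ with $0<\theta_1<\dots<\theta_g<\pi$. Let $D_j$ be the curvature distributions, of rank $m_j$. The \emph{curvature spheres} are the points
\[
K_j=[\cos\theta_j\,x+\sin\theta_j\,\nu:\cos\theta_j:\sin\theta_j]\in\PP(\lambda_x).
\]
For a section $\sigma$ of $\lambda$ and $X\in D_j$ we have $d\sigma(X)\equiv\ell_j(\sigma)X$ modulo $\lambda$, where $\ell_j$ is a linear form with kernel $K_j$.

\subsection*{Focal manifolds}
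The leaves $L_j$ of $D_j$ are round spheres. They are the fibres of a bundle $M\to N_j$, and $K_j$ descends to an immersion of the \emph{focal manifold} $N_j$. Let $K$ be a local lift of it to $V$, and put $\cT=\Span(K,dK)$ and $\cN=\cT^\perp$. Then $\cT/K$ is Euclidean, and $\cN/K$ is Lorentzian of dimension $m_j+2$. The planes $\lambda_x$, $x\in L_j$, are exactly the planes $\Span(K,\sigma)$ with $\sigma\in\cN$ null. In particular $N_j$ determines $M$.

The shape operator $A(\sigma)$ on $\cT/K$ is defined by $\la A(\sigma)dK(X),dK(Y)\ra=-\la\sigma,XYK\ra$. It is linear in $\sigma\in\cN$, and $A(K)=1$. For null $\sigma\notin\R K$ it has $g-1$ distinct eigenvalues $\mu_k$, $k\ne j$, with eigenspaces $dK(D_k)$, and $K_k=[\sigma-\mu_kK]$.

\subsection*{Global structure}
\begin{theorem}[\cite{CCJ,Th}]\label{known}
\begin{enumerate}
\item $M$ is real analytic and lies in an irreducible algebraic set of dimension $n$.
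\item $M$ is taut, and each nondegenerate distance function has $2g$ critical points.
\item $M$ divides $\Sph^{n+1}$ into two ball bundles whose sphere bundles are $M\to N_1$ and $M\to N_g$. The spheres $K_1(x)$ and $K_g(x)$ bound open balls that miss $M$ and lie on opposite sides of it.
\end{enumerate}
\end{theorem}

\subsection*{Morse theory}
We need the following consequence of stratified Morse theory.

\begin{lemma}\label{morse}
Let $Y$ be an irreducible projective subvariety of a complex manifold, with a Whitney stratification whose open stratum is $Y_\reg$. Let $f:Y\to[-\infty,\infty)$ be continuous and the restriction of a smooth function near $f^{-1}[r,r']$, where $r<r'$ are regular values on all strata. Suppose that the following holds whenever $\Theta$ is a limit, at a point of $f^{-1}[r,r']$, of tangent spaces of a stratum of complex codimension $c<k$: either $df|_\Theta\ne0$, or the Levi form of $f$ has at least $k-c$ negative eigenvalues on $\Theta$. Then
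\[
H_i\big(Y_\reg\cap\{f<r'\},\,Y_\reg\cap\{f<r\}\big)=0\qquad\text{for }i<k .
\]
\end{lemma}
\begin{proof}
The hypothesis is open in the $C^2$ topology, so we may assume that $f$ is a Morse function between the two levels. At a critical point of a stratum of codimension $c$, the index is at least the number of negative Levi eigenvalues, hence at least $k-c$. The Morse data for $Y_\reg$ are the product of the tangential and the normal Morse data \cite[Part I]{GM}. The latter are $(c-1)$-connected, by the local Lefschetz theorem for smooth open subsets \cite[Part II]{GM}.
\end{proof}

\section{The polynomial of a Dupin hypersurface}\label{s2}
In this section we prove Theorem~B. The first subsection introduces the complexified Legendre lift, and the second shows that a Hermitian form is semidefinite on all of its planes. The polynomial and its singular set are obtained in the third.

\subsection{The complexification}
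Extend $\la\,,\ra$ bilinearly to $V_\C$. Put $h(\zeta,\zeta')=\la\zeta,\bar\zeta'\ra$, and let $h_0$ be the standard Hermitian product. Thus $h(\zeta)=|X|^2-|y|^2$ and $h_0(\zeta)=|X|^2+|y|^2$ for $\zeta=(X,y)$.

Identify $M$ with its Legendre lift, and let $Z$ be its Zariski closure in the variety of isotropic planes of $V_\C$. By Theorem~\ref{known}, $Z$ is irreducible of dimension $n$. Its tangent spaces are Lagrangian subspaces of $\operatorname{Hom}(\lambda,\lambda^\perp/\lambda)$ for the symplectic form $\la A\sigma_1,B\sigma_2\ra-\la A\sigma_2,B\sigma_1\ra$, where $\sigma_1,\sigma_2$ is a basis of $\lambda$. By Whitney's condition (a), all strata of $Z$ are isotropic. Define a continuous function on $Z$ by
\[
\delta(\lambda)=\det(h|_\lambda)/\det(h_0|_\lambda)\quad\text{if }h|_\lambda>0,\qquad\delta(\lambda)=0\quad\text{otherwise}.
\]

Over a small complexification of $N_j$, the complex null lines of $\cN/K$ form a bundle $B_j$ of smooth quadrics. It is a complexification of $M$, and it is immersed in $Z$ by $(K,\sigma)\mapsto\Span(K,\sigma)$. Let $C_j\subset B_j$ be the compact part lying over $N_j$, and let $C\subset Z$ be the union of the images of the $C_j$.

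A non-real null line of the Lorentzian space $\cN/K$ has $h>0$. Hence $h$ vanishes on the planes of $M$, and on any other plane of $C_j$ it is semidefinite with kernel $K$.

\subsection{Positivity}
\begin{lemma}\label{local}
In a neighbourhood of $C_j$ in $B_j$, the function $\delta$ vanishes only on $C_1\cup\dots\cup C_g$.
\end{lemma}
\begin{proof}
Let $w$ be real analytic coordinates on $N_j$, extended holomorphically, and let $v'=\operatorname{Im}w$. We have $\overline{K(w)}=K(\bar w)$, and both $K$ and $\sigma$ are orthogonal to $K$ and $dK$. So
\begin{equation}\label{taylor}
h(K)=2|dK(v')|^2+O(|v'|^4),\qquad h(\sigma,K)=O(|v'|^2).
\end{equation}
Near a non-real point of $C_j$ we have $h(\sigma)>0$, and the claim follows.

Near $M$ write a point as $x+iv$ in real analytic coordinates. For holomorphic sections $\sigma,\sigma'$ of $\lambda$ that are real on $M$, Taylor expansion gives
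\[
h(\sigma,\sigma')=2\sum_k|v_k|^2\ell_k(\sigma)\ell_k(\sigma')+O(|v|^3),
\]
where $v_k$ is the $D_k$-component of $v$. This is definite for small $v\neq0$ whose angle with every $D_k$ is at least a fixed $\eta>0$. If the angle with some $D_k$ is less than $\eta$, apply \eqref{taylor} to $N_k$. Then $|v'|=O(\eta|v|)$, and $h(\sigma)\ge c|v|^2$ for a section $\sigma$ complementary to $K_k$. The determinant of $h|_\lambda$ is at least $|v'|^2(c_1|v|^2-c_2|v'|^2)$ with $c_1>0$. For small $\eta$ this is positive unless $v'=0$, that is, unless the point lies in $C_k$.
\end{proof}

\begin{lemma}\label{levi}
Let $h|_\lambda>0$, and let $\Theta\subset\operatorname{Hom}(\lambda,\lambda^\perp/\lambda)$ be isotropic of dimension $n-c$. Then the Levi form of $\log\delta$ has at least $2-c$ negative eigenvalues on $\Theta$.
\end{lemma}
\begin{proof}
Identify $\lambda^\perp/\lambda$ with $(\lambda+\bar\lambda)^\perp$, on which $h$ has signature $(n-2,2)$. Choose $\sigma_1,\sigma_2$ orthonormal for $h$, and write $A_i=A\sigma_i$. The Levi form of $\log\det h|_\lambda$ is $H(A)=h(A_1)+h(A_2)$, of signature $(2n-4,4)$.

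The antilinear map $j(A_1,A_2)=(\bar A_2,-\bar A_1)$ preserves $H$, and $H(A,jB)$ is the symplectic form. So if $H>0$ on an isotropic subspace $\Theta'$, then $H>0$ on the orthogonal sum $\Theta'\oplus j\Theta'$, and $\dim\Theta'\le n-2$. Since the Levi form of $\log\det h_0|_\lambda$ is positive definite, the claim follows.
\end{proof}

\begin{proposition}\label{positive}
On the normalization of $Z$, the zero set of $\delta$ is the union of the images of the $C_j$. In particular $h\ge0$ on every plane of $Z$, and $\delta^{-1}(0)=C$. Every divisor of $Z$ meets $C$.
\end{proposition}
\begin{proof}
Apply Lemmas~\ref{morse} and~\ref{levi} to $f=\log\delta$ with $k=2$. Since $Z_\reg$ is connected, so is $Z_\reg\cap\{\delta<\varepsilon\}$ for almost all $\varepsilon>0$. As $Z_\reg$ is dense in the normalization $\hat Z$, the zero set of $\delta$ in $\hat Z$ is connected.

The immersions $B_j\to Z$ lift to open maps $B_j\to\hat Z$, which agree near $M$. By Lemma~\ref{local}, the compact union of the images of the $C_j$ is open in the zero set. Hence it is the whole zero set.

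Suppose that an irreducible divisor misses $C$. Apply Lemma~\ref{morse} to it, with $k=1$ and with $r$ below the minimum of $\log\delta$. Its regular part would be empty, which is absurd.
\end{proof}

\subsection{The polynomial and its singular set}
Let $\Sigma$ be the union of the lines $\PP(\lambda)$, $\lambda\in Z$. It is an irreducible hypersurface of the quadric $\la\zeta,\zeta\ra=0$. So it is cut out there, with multiplicity one, by a real homogeneous polynomial $P$. The next theorem contains Theorem~B.

\begin{theorem}\label{poly}
\begin{enumerate}
\item $P$ has degree $g$, and $h\ge0$ on $\Sigma$. The real points of $\Sigma$ are the spheres in oriented contact with $M$.
\item The maps $K_j$ embed the $N_j$ with disjoint images, and these images form the set of real singular points of $\Sigma$. Near a point of $N_j$, the variety $\Sigma$ is the product of the complexification of $N_j$ with a quadric cone. Its tangent cone in the normal direction is the null cone of $\cN_\C/K$.
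\item Each irreducible component of $\Sing\Sigma$ is the Zariski closure of some $N_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition~\ref{positive} gives $h\ge0$ on $\Sigma$. A real point of $\Sigma$ has $h=0$, so it lies on a plane of $C$, and then on a plane of $M$.

Let $d=\deg P$. For generic $p\in\Sph^{n+1}$, the conic through the points $[p:\cos t:\sin t]$ meets $\Sigma$ in $2d$ distinct points. Its non-real points have $h<0$, so all these intersections are real. They give distinct critical points of the distance from $p$. Hence $d\le g$.

At a generic point $\zeta\in\lambda$, the affine tangent space of $\Sigma$ is $\lambda^\perp$. Therefore $\nabla P(\zeta)\in\lambda$ whenever $\zeta\in\lambda\in Z$, and
\[
\pi_\lambda(\zeta)=\zeta\wedge\nabla P(\zeta)\in\Lambda^2\lambda
\]
is a binary form of degree $d$ on $\lambda$. Its zeros are the singular points of $\Sigma$ on $\PP(\lambda)$. A smooth point of $\Sigma$ lies on exactly one plane of $Z$, so all curvature spheres are singular.

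Let $x\in M$, and let $\zeta$ be a non-real point of $\PP(\lambda_x\otimes\C)$. Since $h(\zeta)=0$, Proposition~\ref{positive} shows that $x$ is the only point of $\hat Z$ whose plane contains $\zeta$. The map from the tautological $\PP^1$-bundle over $\hat Z$ to the quadric is an immersion at $(x,\zeta)$, because $\zeta$ is not a curvature sphere. So $\Sigma$ is smooth at $\zeta$, and $\pi_{\lambda_x}\ne0$. It follows that $d=g$, and that the zeros of $\pi_{\lambda_x}$ are the $K_j(x)$ and are simple.

Now let $K\in N_j$. Write $\nabla P(K)=cK$ and $B=\nabla^2P(K)-c$, so that $B$ is the Hessian of $P$ on the quadric. For null $\sigma\in\cN_\C$ and $\lambda=\Span(K,\sigma)$ we have
\[
\pi_\lambda(K+t\sigma)=t\,K\wedge B\sigma+O(t^2).
\]
Thus every null vector of $\cN_\C/K$ is an eigenvector of $B$, and $B$ is a scalar on this space. The scalar is nonzero, since the zero is simple for real $\sigma$. The holomorphic Morse--Bott lemma gives the local form in (2). The same formula shows that $\pi_\lambda\ne0$ for all $\lambda\in C$.

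If $K_k(x')=K_j(x)$, the local form shows that $N_k$ and $N_j$ have the same space $\cN$ there. So $\lambda_{x'}$ belongs to the leaf $L_j$ through $x$, and $k=j$. This proves (2).

Finally, $\{\pi=0\}$ has pure codimension one in the tautological $\PP^1$-bundle over $Z$, and it maps onto $\Sing\Sigma$. A component of it that does not cover $Z$ lies over a divisor on which $\pi_\lambda=0$. No such divisor exists, since it would meet $C$. So every component covers $Z$, and its image contains some $K_j(x)$. Now (3) follows from (2).
\end{proof}

\section{Monodromy of the curvature spheres}\label{s3}
From now on $g=6$ and all multiplicities equal two. We first determine the Euler classes of the $D_j$. We then use them to show that the curvature spheres are single-valued on $Z$, and draw the consequences for the shape operators.

\subsection{Euler classes}
By Theorem~\ref{known}(3), van Kampen's theorem and the Mayer--Vietoris sequence, $M$ is simply connected and
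\begin{equation}\label{mv}
H^k(M)=H^k(N_1)\oplus H^k(N_6)\qquad(0<k<12).
\end{equation}
The Gysin sequences then give $b_2(M)=2$. Orient the $D_j$, and let $e_j$ be their Euler classes.

\begin{lemma}\label{roots}
The classes $\pm e_j$ form a root system of type $\Gtwo$, with coroots $\pm[L_j]$. We can write $\{1,6\}=\{a,b\}$ and choose the orientations so that $e_b[L_a]=-3$ and $e_a[L_b]=-1$. The distribution $D_a+D_b$ is bracket generating at every point.
\end{lemma}
\begin{proof}
Let $\tau_j$ be a fibrewise antipodal map of $M\to N_j$. Its invariants in $H^*(M)$ are $H^*(N_j)$, and it acts on $H^2(M)$ by the reflection $u\mapsto u-u[L_j]\,e_j$.

Distance functions on $M$ have only even indices, so $e_1\cdots e_6[M]=\chi(M)>0$. Hence the binary sextic $u\mapsto u^6[M]$ is nonzero. Each $\tau_j$ changes its sign, so its finitely many zero lines are permuted by the $\tau_j$ and include their mirrors. The mirrors of $\tau_1$ and $\tau_6$ are distinct rational lines, by \eqref{mv}. Therefore the $\tau_j$ generate a finite subgroup of $\mathrm{GL}_2(\mathbb Z)$, and its order is at most $12$.

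By \eqref{mv}, the group $W=\la\tau_1,\tau_6\ra$ has no invariants in positive degree. So the ring generated by $H^2(M)$ is a quotient of the coinvariant algebra of $W$. It is nonzero in polynomial degree $6$. Hence $|W|=12$, and the ring is the full coinvariant algebra. Consequently each $\tau_j$ lies in $W$, the lattice $H^2(M;\mathbb Z)$ is the root lattice of $\Gtwo$, and $e_j$ is a root with coroot $[L_j]$. Also $e_6[L_1]\,e_1[L_6]=3$.

Since $TM$ is stably trivial, $\sum e_j^2=p_1(M)=0$. Regard the roots as complex numbers. The squares of the short roots are cube roots of unity, and those of the long roots are $-3$ times such numbers. The relation $\sum e_j^2=0$ then holds in $\C$. It forces the number of short $e_j$ to be divisible by $3$, and hence to be $3$, as both lengths occur. The sum over the short $e_j$ has modulus at most $3$, and the sum over the long ones has modulus $0$, $3\sqrt3$ or $9$. So both sums vanish, and the $\pm e_j$ are twelve distinct roots.

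Let $\partial_j$ be integration over the fibres of $M\to N_j$, followed by pullback. Its kernel and its image are both $H^*(N_j)$. By \eqref{mv}, $(\partial_b\partial_a)^3$ is nonzero on $H^{12}(M)$. Thus the endpoint map has nonzero degree on the $12$-manifold of chains of six alternating leaves starting at a given point. Any two points of $M$ are therefore joined by such a chain, and Nagano's theorem \cite{Na} gives the last claim.
\end{proof}

\begin{lemma}\label{span}
The orthogonal complement of $N_j$ in $V$ is zero or a timelike line.
\end{lemma}
\begin{proof}
A vector $u\ne0$ orthogonal to $N_j$ lies in $\cN$ and has $A(u)=0$. So $u\notin\R K$, and $u$ is not null, since $A(u)$ would then have distinct eigenvalues. If $u$ is spacelike, reflection in $u$ reverses the orientation of $L_j$, has fixed points on it, and preserves each eigenbundle $dK(D_k)$. This gives $e_k[L_j]=0$ for all $k\ne j$, contrary to Lemma~\ref{roots}. So the complement is a negative definite subspace of the Lorentzian space $\cN/K$.
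\end{proof}

\subsection{Vanishing classes}
Put $\varphi=h/h_0$ on $\Sigma$, so that $0\le\varphi\le1$. Write $\Sigma_\varepsilon=\Sigma_\reg\cap\{\varphi<\varepsilon\}$.

\begin{proposition}\label{h2}
For almost all $\varepsilon\in(0,1)$, the map $H_2(\Sigma_\varepsilon)\to H_2(\Sigma_\reg)$ is an isomorphism.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{morse} to $\log\varphi$ on $\{0<\varphi<1\}$, with $k=4$. By Theorem~\ref{poly}(3), only the codimensions $0$ and $3$ have to be examined.

A limit of affine tangent spaces of $\Sigma_\reg$ at $\zeta=(X,y)$ has the form $\lambda^\perp$ with $\lambda\in Z$. The function $\varphi$ depends only on $|y|^2/|X|^2$. So $d\varphi$ vanishes on $\lambda^\perp$ only if $\lambda$ contains the vector $(\bar X/|X|^2,\bar y/|y|^2)$. On this vector $h=|X|^{-2}-|y|^{-2}<0$, which is impossible.

Let $\Theta$ be the affine tangent space of $\Sing\Sigma$ at a generic point. All null vectors of $\Theta^\perp$ lie on $\Sigma$, because this holds along the $N_j$. If $h$ were positive definite on $\Theta$, then $\Theta^\perp$ would contain an $h$-negative plane, and so a null vector with $h<0$. Hence $\Theta$, and any limit of such spaces, contains a nonzero vector with $h\le0$. On this vector the Levi form of $\log h$ is nonpositive, and that of $\log\varphi$ is negative.

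Thus $H_2(\Sigma_\varepsilon)\cong H_2(\Sigma_\reg\setminus\{y=0\})$. No plane of $Z$ contains a nonzero vector $(0,y')$. So $\{y=0\}$ meets $\Sigma_\reg$ transversally, in real codimension four, and its removal does not change $H_2$.
\end{proof}

\begin{theorem}\label{rational}
Each curvature sphere $K_j$, and each of the two isotropic line fields in $D_j\otimes\C$, extends rationally to $Z$. The Zariski closures of the six focal manifolds are distinct.
\end{theorem}
\begin{proof}
Let $S\subset\Sing\Sigma$ be a Zariski open set containing the $N_j$, along which $\cN/K$ is nondegenerate and $\Sigma$ has the local form of Theorem~\ref{poly}(2). The planes of $Z$ through $\zeta\in S$ form a smooth quadric surface. Near $\zeta$, the set $\Sigma_\reg$ is homotopy equivalent to the circle bundle of $\mathcal O(-1,-1)$ over this surface. Its second homology is generated by the class that projects to the difference of the two rulings. A choice of ruling thus defines a \emph{vanishing class} in $H_2(\Sigma_\reg)$, which is locally constant in $\zeta$. At a point $K\in N_j$ it is represented, up to sign, by the real sphere $\{[K+t\sigma]\}$, where $t$ is small and $\sigma$ runs through $L_j$. This sphere lies in $\Sigma_\varepsilon$.

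By Theorem~\ref{poly}(2), $C$ is the union of the $C_j$ glued along $M$. Each fibre of $C_j\to N_j$ is a quadric surface, and each line of a ruling meets the real leaf exactly once. The orientation of $D_j$ selects a ruling, and projection along it gives a retraction $C\to M$. The compact semialgebraic set $C$ is a retract of $\{\delta<\varepsilon\}$ for small $\varepsilon$. The map $\zeta\mapsto\Span(\zeta,\nabla P(\zeta))$ sends $\Sigma_\varepsilon$ into $\{\delta<\varepsilon\}$.

Composing, we obtain a map $\Sigma_\varepsilon\to M$ that sends the real spheres above to the leaves $L_j$. By Lemma~\ref{roots} and Proposition~\ref{h2}, the twelve vanishing classes at $K_1(x),\dots,K_6(x)$ are distinct in $H_2(\Sigma_\reg)$. Since $S$ meets each component of $\Sing\Sigma$ in a connected set, the closures of the $N_j$ are distinct.

Let $Z^0\supset M$ be the Zariski open subset of $Z$ on which $\pi_\lambda$ has six distinct zeros, all in $S$. It is connected. The pairs consisting of a zero and a ruling form a twelve-sheeted algebraic covering of $Z^0$. The vanishing class separates its sheets, so the covering is trivial. Over $M$, the tangents of the two rulings at $K_j$ are the isotropic lines of $D_j\otimes\C$.
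\end{proof}

\subsection{The shape operators}
The orientations and the induced metric make the leaves into Riemann surfaces. Let $\sa$ and $\sbb$ be local nonvanishing vector fields of type $(1,0)$ in $D_a\otimes\C$ and $D_b\otimes\C$. We write $(\,\cdots)$ for the module spanned by given vector fields over the complex-valued real analytic functions.

\begin{corollary}\label{shape}
On every leaf, the eigenvalues $\mu_k$ of $A(\sigma)$ are linear functions of the null vector $\sigma$. Moreover, $[\bar\sa,\sbb]\in(\bar\sa,\sbb)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{rational}, $\mu_k$ is a rational function on the complex null cone of a complement of $K$ in $\cN$. It is homogeneous of degree one and satisfies a monic equation. The cone is normal, so $\mu_k$ is linear.

Consider a leaf $L_a$. Parametrize the cone bilinearly by $(z,w)\in\C^2\times\C^2$, so that the real leaf is $w=\bar z$ and $[z]$ is a holomorphic coordinate. By Theorem~\ref{rational}, the line $dK_a(\sbb)$ is spanned by a primitive polynomial vector $u$ of some bidegree $(p,q)$. The conjugate line is spanned by a primitive vector $u^*$ of bidegree $(q,p)$. On the real leaf the first line bundle has degree $q-p=e_b[L_a]=-3$.

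The operator $\prod_{k\ne a,b}(A-\mu_k)$ is polynomial of bidegree $(4,4)$. It is a nonzero rational multiple of $u\otimes u^*+u^*\otimes u$, which is primitive by Gauss's lemma. Hence $p+q\le4$, and $(p,q)=(3,0)$. So $dK_a(\sbb)$ is holomorphic along $L_a$, which means that $[\bar\sa,\sbb]\in(\sa,\bar\sa,\sbb)$. The $\sa$-component is proportional to $\la[\bar\sa,\sbb],\bar\sa\ra=-\la\sbb,\nabla_{\bar\sa}\bar\sa\ra$. It vanishes because $L_a$ is umbilic and $\bar\sa$ is isotropic.
\end{proof}

\section{The focal quadric}\label{s4}
In this section we determine the immersion $K_b$. We show in turn that $N_b$ is a complex quadric, that $K_b$ is given by Hermitian forms, and that these forms come from the Pl\"ucker embedding.

Let $q$ be a nondegenerate quadratic form on $E=\C^7$, with null cone $\hat Q$ and quadric $Q^5$. The group $\Gtwo(\C)$ preserves a rank two distribution $D$ on $Q^5$. The lines tangent to $D$, and the corresponding planes $\Pi\subset E$, are called \emph{special}. The lines $\Lambda^2\Pi$ form the adjoint variety in $\PP(\mathfrak g_2)$, where $\mathfrak g_2\subset\Lambda^2E$.

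\subsection{The complex structure}
\begin{proposition}\label{quadric}
$M$ has a complex structure for which $M\to N_b$ is isomorphic to $\PP(D)\to Q^5$. The leaves $L_a$ are mapped biholomorphically onto the special lines.
\end{proposition}
\begin{proof}
Let $\cF$ be the module spanned by $\sa$, $\sbb$ and their iterated brackets, and let $\cF_k$ be the part spanned by brackets of length at most $k$. Corollary~\ref{shape}, its conjugate and the Jacobi identity give
\begin{equation}\label{commute}
[\bar\sa,\cF]\subset\cF+(\bar\sa),\qquad[\bar\sbb,\cF]\subset\cF+(\bar\sbb).
\end{equation}
Along $L_a$, the line $dK_a(\sbb)$ is spanned by a cubic polynomial in an affine coordinate. Along $L_b$, the line $dK_b(\sa)$ is holomorphic of degree $-1$, so it is spanned by a linear polynomial. Therefore
\begin{equation}\label{serre}
\ad_\sa^4\sbb\in\cF_4+(\bar\sa),\qquad\ad_\sbb^2\sa\in\cF_2+(\bar\sbb).
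\end{equation}
These are the Serre relations of $\Gtwo$, up to terms of lower order. By Serre's theorem \cite[\S18]{Hu}, applied to the associated graded module, $\mathcal G=\cF+(\bar\sa,\bar\sbb)$ is spanned by $\bar\sa$, $\bar\sbb$ and the six fields
\begin{equation}\label{six}
\sa,\quad\sbb,\quad[\sa,\sbb],\quad\ad_\sa^2\sbb,\quad\ad_\sa^3\sbb,\quad[[\sa,\sbb],\ad_\sa^2\sbb].
\end{equation}

Suppose that $\bar\sa$ and $\bar\sbb$ are dependent modulo $\cF$ on an open set. On a smaller one, \eqref{commute} gives $[\bar\sa,\bar\sbb]\in\mathcal G$. Then $\mathcal G$ is involutive of rank at most $8$, which contradicts Lemma~\ref{roots}. So the terms $\bar\sa$ and $\bar\sbb$ in \eqref{serre} are absent, and $\cF$ is spanned by the fields \eqref{six}.

By \eqref{commute}, $\cF+\bar\cF$ is involutive, so it equals $TM\otimes\C$ at every point. Hence the fields \eqref{six} and their conjugates form a frame, and $\cF$ is the $(1,0)$-bundle of a complex structure. The conjugate of \eqref{commute} shows that the line fields $(\sa)$ and $(\sbb)$ are holomorphic.

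Thus $N_b$ is a compact simply connected complex manifold. The module $\cF_2$ descends to a holomorphic distribution $D$ on it with growth vector $(2,3,5)$, and $M=\PP(D)$. The leaves $L_a$ give immersed rational curves tangent to $D$, one in each direction.

Cartan's curvature of $D$ is a holomorphic section of $S^4D^*$. It vanishes on these curves, since $\PP^1$ has no holomorphic quartic differentials, so it is zero. By Cartan's theorem \cite{Ca,CS}, $(N_b,D)$ is locally isomorphic to the model on $Q^5$, whose local automorphisms extend to elements of $\Gtwo(\C)$. The developing map $N_b\to Q^5$ is then a covering, hence an isomorphism. Finally $c_1(N_b)[L_a]=2-e_b[L_a]=5$, so the leaves $L_a$ become lines.
\end{proof}

\subsection{Hermitian forms}
\begin{lemma}\label{linear}
A germ of a holomorphic immersion $Q^5\to\PP^N$ that is projective on each special line is induced by a linear map on $E$.
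\end{lemma}
\begin{proof}
Identify a big cell of $Q^5$ with the nilpotent group whose Lie algebra $\mathfrak n$ is generated by a plane $D_0$, with the relations $\ad_X^3Y=0$ for $X,Y\in D_0$. The special lines are the integral curves of the left invariant fields $X\in D_0$. The linear forms on $E$ are affine along them.

Let $k$ be a lift of the germ to $\C^{N+1}$. For $X\neq0$ in $D_0$ there is a function $\vartheta(X)$ with $(X+\vartheta(X))^2k=0$. It is determined by the condition $X^2k+2\vartheta(X)Xk\in\C k$. So it is holomorphic and homogeneous in $X$, hence linear. Put $\nabla_X=X+\vartheta(X)$. Then $\nabla_X^2k=0$ and $\nabla_Y\nabla_Xk=-\nabla_X\nabla_Yk$.

The operator $\Phi=\ad_{\nabla_X}^3\nabla_Y$ is multiplication by a function. Expanding it gives
\[
\Phi k=4\nabla_X^3\nabla_Yk,\qquad\Phi\nabla_Xk=-\nabla_X^4\nabla_Yk .
\]
Hence $5\Phi\nabla_Xk=-(X\Phi)k$, and $\Phi=0$ because the germ is an immersion. So $\nabla$ extends to a flat connection, and after rescaling $k$ we have $X^2k=0$ for all $X\in D_0$.

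The Taylor series of solutions of these equations are the linear forms on $U(\mathfrak n)/U(\mathfrak n)S^2D_0$. This quotient is the $7$-dimensional $\Gtwo$-module, by the standard presentation of irreducible modules \cite[\S21.4]{Hu}. So the solutions are the linear forms on $E$.
\end{proof}

\begin{corollary}\label{hermitian}
There is a sesquilinear map $\kappa:E\times E\to V_\C$, linear in its first argument, with $\kappa(w,z)=\overline{\kappa(z,w)}$ and $K_b(z)=[\kappa(z,z)]$ for $z\in Q^5$.
\end{corollary}
\begin{proof}
By Corollary~\ref{shape}, $K_b$ has bidegree $(1,1)$ on every special line. Extend $K_b$ holomorphically to a neighbourhood of the diagonal in $Q^5\times\overline{Q^5}$. Being projective in the first variable along special lines is expressed by identities among the holomorphic derivatives, so it holds for the extension. By Lemma~\ref{linear} and symmetry, the extension is projective in each variable separately. A separately rational map is rational \cite[Chapter IX]{BM}, and here its bidegree is $(1,1)$. It has no base points near the diagonal, and it can be scaled to be Hermitian since $K_b$ is real.
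\end{proof}

\begin{lemma}\label{isotropic}
Let $0\ne z_0\in\hat Q$. The map $S=\kappa(\cdot,z_0)$ has rank $6$. Its kernel is complementary to $z_0^\perp$, and its image is an isotropic subspace of $\cT_\C$. If the leaf $L_a$ through $x\in M$ corresponds to the special plane $\Pi$, then
\begin{equation}\label{orth}
K_a(x)\perp\kappa(E,\Pi).
\end{equation}
\end{lemma}
\begin{proof}
The sphere $K_a(x)$ lies in $\cN$ at every point of the line $\PP(\Pi)\subset N_b$. So it is orthogonal to $\kappa(z',z)$ for $z\in\Pi$ and $z'\in z^\perp$. By analytic continuation it is orthogonal to $\kappa(z',w)$ for $z,w\in\Pi$ and $z'\in z^\perp$. The spaces $z^\perp$, $z\in\Pi$, span $E$, which proves \eqref{orth}.

Put $K=Sz_0$. The map $S$ is injective on $z_0^\perp$, and its image $\cT^{1,0}=S(z_0^\perp)$ satisfies $\cT^{1,0}\cap\overline{\cT^{1,0}}=\C K$. Let $\cN'$ be the span of the $K_a(x)$ for $x$ in the leaf $L_b$ over $z_0$. Then $\cN'+\R K=\cN$, and $S(E)\perp\cN'$ by \eqref{orth}. Analytic continuation shows that $\la Sz,Sz\ra=0$ on $\hat Q$. Hence $\la Sz,Sz\ra=c\,q(z)$ for a constant $c$.

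Suppose that $c\ne0$. Then $S(E)$ and its conjugate are $7$-dimensional subspaces of $\cN'^\perp$, which has dimension at most $12$. Their intersection $I$ therefore has dimension at least two. Since $S(E)\cap K^\perp=\cT^{1,0}$, we have $I\cap K^\perp=\C K$. So $I$ is the complexification of a Lorentzian plane, and it contains a second real null line. This line is spanned by $Sz'$ for some $z'\in\hat Q$, so it lies in the Zariski closure of $N_b$. By Theorems~\ref{poly}(2) and~\ref{rational}, it equals $K_b(z_1)$ for some point $z_1\ne[z_0]$ of $Q^5$.

For each $x$ in the leaf over $z_0$, the spheres $K_a(x)$ and $K_b(z_1)$ are thus in oriented contact. By Theorem~\ref{known}(3) they bound balls on opposite sides of $M$. So the point of contact lies on $M$, and both spheres are tangent to $M$ there. By Theorem~\ref{poly}(2), this point belongs to the leaf $L_a$ through $x$ and to the leaf $L_b$ over $z_1$. Thus $z_1$ lies on every special line through $[z_0]$, which is impossible.

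Hence $c=0$. So $S(E)$ is isotropic and orthogonal to $\cN'+\R K=\cN$. Isotropic subspaces of $\cT_\C$ have dimension at most $6$, so $S(E)=\cT^{1,0}$.
\end{proof}

\subsection{The real structure}
For a $4$-form $\psi$ on $\R^7$, define operators $\hat\psi$ and $R_\psi=1+\hat\psi$ on $\Lambda^2\R^7$ by $\la\hat\psi\omega,\omega'\ra=\la\psi,\omega\wedge\omega'\ra$.

\begin{proposition}\label{plucker}
There is a real form $\R^7$ of $E$ on which $q$, suitably scaled, is Euclidean, and which identifies $Q^5$ with $\Gr$ so that
\[
K_b(\omega)=[\zeta_0+T\omega].
\]
Here $\la\zeta_0,\zeta_0\ra=-1$, and $T:\Lambda^2\R^7\to\zeta_0^\perp$ is linear with nondegenerate image. Moreover $T^*T=R_\psi$ for a $4$-form $\psi$, and $R_\psi$ has signature $(14,1)$ or $(14,0)$.
\end{proposition}
\begin{proof}
The kernels in Lemma~\ref{isotropic} form an antiholomorphic line bundle over $Q^5$. It is topologically isomorphic to $E/z^\perp\cong\mathcal O(1)$. So it is spanned by $\rho z$ for an antilinear map $\rho:E\to E$, and $q(\rho z,z)\ne0$ for $0\neq z\in\hat Q$. By Lemma~\ref{isotropic} and conjugation, there are $\zeta_0\in V_\C$ and $k\in\C$ with
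\begin{equation}\label{rho}
\kappa(y,\rho y)=q(y)\zeta_0,\qquad\la\kappa(y,w),\kappa(z,w)\ra=k\,q(y,z)\,\overline{q(w)}
\end{equation}
for all $y,z,w\in E$.

We first show that $\rho$ is invertible. Let $\rho u=0$ with $u\ne0$. Then $u\notin\hat Q$, so $\zeta_0=0$, and polarization gives $\kappa(u,\rho y)=0$ for all $y$. The kernel of $\rho$ is a line, so we can choose $y$ with $0\ne\rho y\in\hat Q$. Then $\kappa(\cdot,\rho y)$ kills both $u$ and $y$, contrary to Lemma~\ref{isotropic}.

From \eqref{rho} we get $q(y)\la\zeta_0,\kappa(z,\rho y)\ra=k\,q(y,z)\overline{q(\rho y)}$. If $\rho$ does not preserve $\hat Q$, this forces $k=0$. Then $\zeta_0$ is orthogonal to the span of $N_b$ and lies in it, so $\zeta_0=0$ by Lemma~\ref{span}. In either case $\kappa(y,\rho y)=0$ whenever $\rho y\in\hat Q$. Since also $\kappa(\rho^2y,\rho y)=0$, all these $y$ are eigenvectors of $\rho^2$. So $\rho^2$ is a scalar. It is real, and positive because $\dim E$ is odd. After scaling, $\rho$ is the conjugation of a real form $\R^7$.

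If $\zeta_0=0$, then $\kappa$ is skew on $\R^7$. Each coordinate of $\kappa$ is then a Hermitian form with equally many positive and negative eigenvalues. It vanishes on a subspace of dimension four, hence somewhere on $Q^5$. But the last coordinate of $K_b$ is $\sin\theta_b\ne0$.

So $\zeta_0\ne0$, and $\rho$ preserves $\hat Q$. We may assume that $q$ is real. It is definite because $q(\rho z,z)\neq0$ on $Q^5$, and we take it to be Euclidean. Now
\begin{equation}\label{kappa}
\kappa(y,\bar z)=\la y,z\ra\zeta_0+iT(y\wedge z)
\end{equation}
with $\zeta_0$ and $T$ real, which gives the formula for $K_b$.

Since $K_b(\pm\omega)$ is null, $T\omega\perp\zeta_0$ and $\la T\omega,T\omega\ra=-\la\zeta_0,\zeta_0\ra$ on $\Gr$. This number is positive, as $N_b$ is spacelike and has decomposable tangent vectors. We scale it to be $1$. The quadratic forms vanishing on $\Gr$ are those given by $4$-forms, so $T^*T=R_\psi$. Lemma~\ref{span} gives the remaining claims.
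\end{proof}

\section{The classification}\label{s5}
It remains to decide which $4$-forms occur. In the first subsection we show that $\psi$ is one of the $\psi_s$. In the second we verify that all of these occur, and in the third that they are inequivalent.

\subsection{The $4$-form}
\begin{lemma}\label{decomp}
Let $y,y'$ be a basis of a special plane $\Pi$. Then $(1-\hat\psi)(y\wedge y')$ is nonzero and decomposable, and its plane $\Pi^\sharp$ is orthogonal to $\Pi$.
\end{lemma}
\begin{proof}
Put $\beta=(1-\hat\psi)(y\wedge y')$. The plane $\Pi$ depends holomorphically on $x\in M$, and $\kappa$ is antilinear in its second argument. Differentiating \eqref{orth} therefore shows that $\kappa(E,\Pi)$ is orthogonal to the $6$-dimensional space $U=\C K_a+dK_a(\cF)$.

By Lemma~\ref{isotropic}, the metric and all shape operators of $N_b$ vanish on pairs of $(1,0)$-vectors. So the eigenspaces $dK_b(D_j)$, $j\ne b$, are complex lines. Hence $\cF$ lies in the sum of $D_b\otimes\C$ and one isotropic line from each other $D_j\otimes\C$. Thus $\la\,,\ra$ has rank at most $2$ on $U$, and rank at most $6$ on the $10$-dimensional space $U^\perp$. Its rank on $\kappa(\Pi,E)=\overline{\kappa(E,\Pi)}$ is therefore at most $6$.

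On the other hand, $\kappa(y,E)$ and $\kappa(y',E)$ are isotropic, and \eqref{kappa} gives
\[
\la\kappa(y,\bar z),\kappa(y',\bar z')\ra=-\la\beta,z\wedge z'\ra .
\]
So the rank on $\kappa(\Pi,E)$ is twice the rank of $\beta$, and $\beta$ has rank at most $2$. Clearly $\la\beta,\Pi\wedge E\ra=0$.

Finally choose $y'\perp\bar y$. Then $\eta=y\wedge\bar y'$ is a complex tangent vector of $\Gr$, and $\la\beta,\bar y\wedge\bar y'\ra=\la R_\psi\eta,\bar\eta\ra>0$.
\end{proof}

\begin{proposition}\label{form}
After an orthogonal change of coordinates, $\psi=\psi_s$ with $0<s\le\frac12$.
\end{proposition}
\begin{proof}
The special planes through $y\in Q^5$ form a line in $\PP(\Lambda^2E)$. By Lemma~\ref{decomp}, $1-\hat\psi$ maps it isomorphically onto a line of decomposable bivectors. So the planes $\Pi^\sharp$ with $\Pi\ni y$ meet in a single point $\gamma(y)\in\PP(E)$. This defines a holomorphic map $\gamma$ with $\gamma^*\mathcal O(1)=\mathcal O(d)$ for some $d$.

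On $M$ let $u_1=c_1(\mathcal O_{Q^5}(1))$ and $u_2=-c_1(\Pi)=-c_1(\Pi^\sharp)$. Then $c_2(\Pi)=u_1(u_2-u_1)$ and $c_2(\Pi^\sharp)=du_1(u_2-du_1)$. Both classes come from $N_a$, hence so does $d(1-d)u_1^2$. By \eqref{mv}, $d=0$ or $d=1$. If $d=0$, a fixed vector is orthogonal to all special planes, which is impossible.

So $\gamma$ is induced by a linear map, and $\Pi^\sharp=\gamma\Pi$. On the compact adjoint variety, $1-\hat\psi$ and $\Lambda^2\gamma$ are proportional by a holomorphic factor, which must be constant. Thus $1-\hat\psi$ is a multiple of $\Lambda^2\gamma$ on $\mathfrak g_2$. Since $\gamma\Pi\perp\Pi$, the symmetric part of $\gamma$ is a scalar, and its skew part lies in $\mathfrak g_2^\perp\cong\C^7$. So $\gamma$, and with it $\hat\psi|_{\mathfrak g_2}$, is invariant under the stabilizer in $\Gtwo(\C)$ of a vector of $\C^7$. This group has dimension at least $8$.

The restriction $\hat\psi|_{\mathfrak g_2}$ determines $\psi$. Indeed, let $\chi$ be a $4$-form with $\hat\chi|_{\mathfrak g_2}=0$. Then $\la\hat\chi\omega,\omega\ra$ depends only on the $\mathfrak g_2^\perp$-component of $\omega$, and it vanishes for decomposable $\omega$. The components of decomposable bivectors are the cross products, which are dense in $\C^7$. So $\chi=0$.

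As $\psi$ is real, its stabilizer in $\mathfrak{so}(7)$ has dimension at least $8$. The maximal subalgebras of $\mathfrak{so}(7)$ are $\mathfrak{so}(6)$, $\mathfrak{so}(5)\oplus\mathfrak{so}(2)$, $\mathfrak{so}(4)\oplus\mathfrak{so}(3)$ and $\mathfrak g_2$. So the stabilizer contains $\mathfrak{su}(3)$, $\mathfrak{so}(5)$ or $\mathfrak{so}(4)\oplus\mathfrak{so}(3)$. In the last two cases $\psi$ is a multiple of the volume form of some $\R^4$. Then $\dim\ker R_\psi\le3$, whereas this dimension is $6$ or $7$.

Hence $\psi$ is $\mathrm{SU}(3)$-invariant. After a rotation, $\psi=-\frac t2\Omega\wedge\Omega+s\,v\wedge\Re\Upsilon$ with $s\ge0$. The operator $R_\psi$ is $1+t$ on $\mathfrak{su}(3)$ and $1-2t$ on $\Omega$. For a unit vector $u\in\C^3$, it acts on the pair $(\iota_u\Re\Upsilon/\sqrt2,\ v\wedge u)$ by the matrix
\[
\begin{pmatrix}1-t&\sqrt2\,s\\ \sqrt2\,s&1\end{pmatrix}.
\]
The signature is $(14,1)$ or $(14,0)$ exactly when $t=1-2s^2$ and $s\le\frac12$. For $s=0$ the kernel contains the forms $\iota_u\Re\Upsilon$. These are tangent to $\Gr$ at complex lines, so $N_b$ would not be spacelike.
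\end{proof}

\subsection{The hypersurfaces $M_s$}
Let $K(\omega)=\zeta_0+T_s\omega$ for $\omega\in\Gr$. The forms $\frac12\Omega\wedge\Omega$ and $\frac12\Omega\wedge\Omega-v\wedge\Re\Upsilon$ are calibrations, so $\psi_s$ has comass at most $1-2s^2<1$. Hence $K$ is a spacelike immersion. By definition, $M_s$ consists of the isotropic planes $\Span(K,\zeta)$ with $\zeta\in\cN$.

For $s=\frac12$, the map $T_s$ is a multiple of the projection onto the compact form of $\mathfrak g_2$. Its image $T_s(\Gr)$ is a singular adjoint orbit in $\Sph^{13}$. So $M_{1/2}$ is the homogeneous isoparametric family.

\begin{proposition}\label{exist}
For $0<s<\frac12$, the Legendre submanifold $M_s$ is Lie equivalent to an embedded hypersurface with six principal curvatures of multiplicity two.
\end{proposition}
\begin{proof}
Describe $\zeta\in V$ by $\xi=T_s^*\zeta$ and $c=-\la\zeta,\zeta_0\ra$. Then $\xi$ ranges over the image of $R=R_{\psi_s}$, which consists of the forms
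\[
\xi=X+v\wedge u+s\,\iota_u\Re\Upsilon,\qquad X\in\mathfrak u(3),\ u\in\C^3 .
\]
We have $\la\zeta,\zeta\ra=q^*(\xi)-c^2$, where
\[
q^*(\xi)=\la R^{-1}\xi,\xi\ra=|u|^2+\frac{|X_0|^2}{2(1-s^2)}-\frac{\la X,\Omega\ra^2}{3(1-4s^2)}
\]
and $X_0$ is the $\mathfrak{su}(3)$-part of $X$.

On $Q^5$, the function $\la\zeta,K\ra$ equals $H(z,z)/|z|^2$, where $H=i\xi-c$ with a suitable sign convention for $\xi$ as a matrix. The vector $\zeta$ lies in $\cN$ at $z$ if and only if $Hz=0$. In that case $-A(\zeta)$ is given by a positive multiple of the restriction of $H$ to $\{z,\bar z\}^\perp$. So all curvature spheres have even multiplicity. A multiplicity larger than two would require a nonzero null vector $\zeta$ of one of the following two kinds.

\emph{(i) $c=0$ and $\xi$ has rank two.} If $u\ne0$, then $\xi=(v+w)\wedge u$ with $w\in\C^3$. This is orthogonal to $\iota_u\Re\Upsilon$, contrary to $s\ne0$. So $\xi\in\mathfrak u(3)$ is a multiple of a complex line. For a unit complex line, $3q^*=(1-s^2)^{-1}-(1-4s^2)^{-1}\ne0$. Thus $\zeta$ is not null.

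\emph{(ii) $c=1$ and $\xi$ is an orthogonal complex structure on a hyperplane.} Then $\xi^2=-1+\mathbf n\otimes\mathbf n$ for a unit vector $\mathbf n=\alpha v+w$. Suppose that $u\ne0$, and let $B$ be the antilinear map of $\C^3$ given by $s\,\iota_u\Re\Upsilon$. It kills $\C u$. Comparing components gives
\[
|w|^2=|u|^2=1-\alpha^2,\qquad Xu=\alpha w,\qquad(X+B)^2=-1+u\otimes u+w\otimes w .
\]
Evaluate the last identity on $u$ and on $iu$, and subtract. This gives $\la w,iu\ra^2-\la w,u\ra^2=|u|^4$, so $w=\pm iu$. Hence $X$ preserves $\C u$, and $X+B$ is a complex structure on $(\C u)^\perp$. As $B\ne0$ is self-dual there, so is $X$. After changing the sign of $\alpha$ if necessary, we get
\[
X=i\operatorname{diag}(\alpha,x,x),\qquad|u|^2=1-\alpha^2,\qquad x^2=1-s^2|u|^2 .
\]
The same description holds if $u=0$. Substitution gives
\[
q^*(\xi)-1=-\alpha^2+\frac{(\alpha-x)^2}{3(1-s^2)}-\frac{(\alpha+2x)^2}{3(1-4s^2)}
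=-\frac{\big((1-2s^2)\alpha+x\big)^2}{(1-s^2)(1-4s^2)} .
\]
This is nonzero, since $x^2\ge1-s^2>(1-2s^2)^2\alpha^2$. Again $\zeta$ is not null.

So there are six curvature spheres of multiplicity two at every point. On each plane of $M_s$, the point with $c=0$ is one of them, because $\ker\xi$ then contains $z,\bar z$ and has odd dimension. By compactness, the other five stay away from $\zeta_0^\perp$. Let $\zeta_1\perp\zeta_0$ be timelike. For small $\varepsilon>0$, no curvature sphere is orthogonal to $\zeta_0+\varepsilon\zeta_1$. Apply a Lie transformation that takes the orthogonal complement of this vector to the space of point spheres. Then $M_s$ becomes an immersed hypersurface.

If $\zeta$ lies on a plane of $M_s$ and is not a curvature sphere there, then $\ker H=\C z$. So $\zeta$ determines $z$, and hence the plane. The immersion is therefore injective.
\end{proof}

\subsection{Proof of Theorem A}
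By Propositions~\ref{plucker} and~\ref{form} and Witt's theorem, an element of $\mathrm O(V)$ takes $N_b$ to the focal manifold $K(\Gr)$ of some $M_s$. So $M$ is Lie equivalent to $M_s$. All values of $s$ occur, by Proposition~\ref{exist}.

For $s<\frac12$, the manifold $K(\Gr)$ spans $V$. Each focal manifold of an isoparametric hypersurface lies in a hyperplane of $V$, because $\theta_j$ is constant. So $M_s$ is Lie equivalent to an isoparametric hypersurface only for $s=\frac12$.

Now let $f\in\mathrm O(V)$ map $M_s$ to $M_{s'}$, where $s,s'<\frac12$. Renumber the focal manifolds cyclically by $\mathbb Z_6$, with $N_0=K(\Gr)$. The reflection in $\zeta_0^\perp$ preserves $M_s$ and $N_0$, and it reverses the cyclic order. So it maps $N_j$ to $N_{-j}$, and the focal manifold contained in $\zeta_0^\perp$ is $N_3$.

Suppose that $f(N_0)=N_j'$ with $j\neq0,3$. The reflections of $M_s$ and $M_{s'}$ then combine to an automorphism of $M_{s'}$ that shifts the indices by $2j$. Composing $f$ with a power of it, we may assume that $j=0$ or $j=3$. Since $N_0$ spans $V$, we have $j=0$. Then $f(N_3)=N_3'$, and $f\zeta_0=\pm\zeta_0$ by Lemma~\ref{span}. Thus $f$ maps $T_s(\Gr)$ to $T_{s'}(\Gr)$.

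Consider the positive definite form $\int_{T_s(\Gr)}\la p,\cdot\ra^2\,d\mathrm{vol}(p)$ on $\zeta_0^\perp=\R^{14,1}$. It has exactly one timelike eigenline. This line is $\mathrm{SU}(3)$-invariant, so it is spanned by $T_s\Omega$. For a unit vector $\mathbf n$ on it,
\[
\max_{\omega\in\Gr}|\la T_s\omega,\mathbf n\ra|=\sqrt{(1-4s^2)/3}.
\]
This number is preserved by $f$, so $s=s'$. \qed

\begin{corollary}
Every hypersurface as in Theorem~A is diffeomorphic to $\Gtwo/T^2$. If it is isoparametric, it is congruent to an adjoint orbit of $\Gtwo$.
\end{corollary}
\begin{proof}
The first claim is contained in Proposition~\ref{quadric}. For an isoparametric hypersurface, the timelike lines of Lemma~\ref{span} span the factor $\R^2$ of $V$. A Lie equivalence with an adjoint orbit therefore preserves this factor. So it is the composition of an isometry and a parallel displacement.
\end{proof}

The second claim is the theorem of Miyaoka \cite{Mi2}; see also \cite{QT}.

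\begin{thebibliography}{99}
\bibitem{Ab} U. Abresch, \emph{Isoparametric hypersurfaces with four or six distinct principal curvatures}, Math. Ann. 264 (1983), 283--302.
\bibitem{BM} S. Bochner, W. T. Martin, \emph{Several complex variables}, Princeton University Press, 1948.
\bibitem{CS} A. \v Cap, J. Slov\'ak, \emph{Parabolic geometries I}, Amer. Math. Soc., 2009.
\bibitem{Ca} \'E. Cartan, \emph{Les syst\`emes de Pfaff \`a cinq variables et les \'equations aux d\'eriv\'ees partielles du second ordre}, Ann. Sci. \'Ecole Norm. Sup. 27 (1910), 109--192.
\bibitem{Ce} T. E. Cecil, \emph{Compact Dupin hypersurfaces}, arXiv:2101.05316; \emph{Taut and Dupin submanifolds (updated version)}, arXiv:2609.12152.
\bibitem{CCJ} T. E. Cecil, Q.-S. Chi, G. R. Jensen, \emph{On Kuiper's question whether taut submanifolds are algebraic}, Pacific J. Math. 234 (2008); arXiv:math/0512089.
\bibitem{CR} T. E. Cecil, P. J. Ryan, \emph{Geometry of hypersurfaces}, Springer, 2015.
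\bibitem{DN} J. Dorfmeister, E. Neher, \emph{Isoparametric hypersurfaces, case $g=6$, $m=1$}, Comm. Algebra 13 (1985), 2299--2368.
\bibitem{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem{GH} K. Grove, S. Halperin, \emph{Dupin hypersurfaces, group actions and the double mapping cylinder}, J. Differential Geom. 26 (1987), 429--459.
\bibitem{HPT} W.-Y. Hsiang, R. S. Palais, C.-L. Terng, \emph{The topology of isoparametric submanifolds}, J. Differential Geom. 27 (1988), 423--460.
\bibitem{Hu} J. E. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Springer, 1972.
\bibitem{Mi1} R. Miyaoka, \emph{Compact Dupin hypersurfaces with three principal curvatures}, Math. Z. 187 (1984), 433--452.
\bibitem{Mi2} R. Miyaoka, \emph{Isoparametric hypersurfaces with $(g,m)=(6,2)$}, Ann. of Math. 177 (2013), 53--110; Errata, ibid. 183 (2016), 1057--1071.
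\bibitem{MO} R. Miyaoka, T. Ozawa, \emph{Construction of taut embeddings and Cecil--Ryan conjecture}, in: Geometry of manifolds, Academic Press, 1989, 181--189.
\bibitem{Mu} H. F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. 251 (1980), 57--71; 256 (1981), 215--232.
\bibitem{Na} T. Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966), 398--404.
\bibitem{OSWW} G. Occhetta, L. E. Sol\'a Conde, K. Watanabe, J. A. Wi\'sniewski, \emph{Fano manifolds whose elementary contractions are smooth $\PP^1$-fibrations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).
\bibitem{PT} U. Pinkall, G. Thorbergsson, \emph{Deformations of Dupin hypersurfaces}, Proc. Amer. Math. Soc. 107 (1989), 1037--1043.
\bibitem{QT} C. Qian, Z. Tang, \emph{A concise proof of homogeneity of an isoparametric hypersurface with $(g,m)=(6,2)$}, arXiv:2609.16658.
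\bibitem{Si} A. Siffert, \emph{A new structural approach to isoparametric hypersurfaces in spheres}, Ann. Global Anal. Geom. 52 (2017).
\bibitem{St} S. Stolz, \emph{Multiplicities of Dupin hypersurfaces}, Invent. Math. 138 (1999), 253--279.
\bibitem{Th} G. Thorbergsson, \emph{Dupin hypersurfaces}, Bull. London Math. Soc. 15 (1983), 493--498.
\end{thebibliography}
\end{document}
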